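\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\Mcg}{\mathrm{Mod}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[Mapping class groups and $\Out(F_n)$]
{Homomorphisms from mapping class groups to the outer automorphism group of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an orientable surface of genus $g\ge 5$ with one boundary component. We classify the homomorphisms $\Mcg(S)\to\Out(F_n)$ for $n<2^g-1$. Each of them is obtained by attaching copies of $S$ to a graph and letting a mapping class act on all the copies at once. In the same range, the mapping class group of the closed orientable surface of genus $g$, and the twist subgroups of the closed nonorientable surfaces of genus $2g+1$ and $2g+2$, have no nontrivial homomorphism to $\Out(F_n)$. These results hold for every $n$ if a Dehn twist acts unipotently on the homology of $F_n$.
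\end{abstract}

\maketitle

\section{Introduction}

We write $\Sigma_{g,b}$ for the compact orientable surface of genus $g$ with $b$ boundary components, $\Sigma_g$ for $\Sigma_{g,0}$, and $N_h$ for the closed nonorientable surface of genus $h$. Elements of the mapping class group $\Mcg(S)$ fix the boundary of $S$ pointwise, and preserve orientation if $S$ is orientable. Dehn twists generate a subgroup $\mathcal{T}(N_h)$ of index $2$ in $\Mcg(N_h)$. The free group of rank $n$ is denoted by $F_n$.

The group $\Mcg(\Sigma_{g,1})$ acts on $\pi_1(\Sigma_{g,1})\cong F_{2g}$. More generally, let $X_0$ be a finite graph, not necessarily connected, and let $X$ be obtained by attaching $k\ge 0$ copies of $\Sigma_{g,1}$ to $X_0$ by continuous maps of their boundaries. Suppose that $X$ is connected, and that we are given an isomorphism $\pi_1(X)\cong F_n$. A mapping class acts on $X$ by acting on every copy of $\Sigma_{g,1}$ and fixing $X_0$. We call the resulting homomorphism $\Mcg(\Sigma_{g,1})\to\Out(F_n)$ \emph{diagonal}. We prove that, up to a rank exponential in the genus, there are no other homomorphisms.

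\begin{Theorem}\label{Main}
Let $g\ge 5$ and $n<2^g-1$.
\begin{itemize}
\item[(a)] Every homomorphism $\Mcg(\Sigma_{g,1})\to\Out(F_n)$ is diagonal.
\item[(b)] Every homomorphism $\Mcg(\Sigma_g)\to\Out(F_n)$ is trivial.
\item[(c)] For $h\in\{2g+1,2g+2\}$, every homomorphism $\mathcal{T}(N_h)\to\Out(F_n)$ is trivial. Hence every homomorphism $\Mcg(N_h)\to\Out(F_n)$ has image of order at most $2$.
\end{itemize}
\end{Theorem}

For $n=2g$ this gives the following.

\begin{Corollary}\label{Cor}
For $g\ge 5$, every nontrivial homomorphism $\Mcg(\Sigma_{g,1})\to\Out(F_{2g})$ is conjugate to the action on $\pi_1(\Sigma_{g,1})$.
\end{Corollary}

The bound on $n$ is used only to control the eigenvalues of one Dehn twist.

\begin{Theorem}\label{Main2}
Let $g\ge 5$ and let $n$ be arbitrary. The conclusions of Theorem \ref{Main} hold for every homomorphism under which the Dehn twist about a nonseparating curve (with nonorientable complement, in case (c)) acts unipotently on $H_1(F_n;\Q)$.
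\end{Theorem}

Much is known when the target is another mapping class group. Automorphisms were determined by Ivanov \cite{I} for orientable surfaces, and by Atalan and Szepietowski \cite{AtSz} for nonorientable ones. In the orientable case, Castel \cite{Cas} and Aramayona and Souto \cite{AS} classified arbitrary homomorphisms in a linear range of genera. The result closest to ours is due to De Pool \cite{DP}: homomorphisms between pure mapping class groups of orientable surfaces of genera $g\ge4$ and $g'\le 6\cdot 2^{g-4}$ are induced by families of disjoint embeddings. Theorem \ref{Main}(a) is its counterpart for a target which carries no surface to begin with.

Homomorphisms between lattices, mapping class groups and the groups $\Out(F_n)$ are discussed in \cite{BV}, and those from higher rank lattices to $\Out(F_n)$ have finite image \cite{BW}. For homomorphisms from mapping class groups to $\Out(F_n)$, the earlier results known to us come from linear representations. They give triviality for $n<2g$ \cite{FrH,Ko}, and describe the action on homology in a quadratic range \cite{Bre,KW}.

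An exponential bound in Theorem \ref{Main} is necessary. The group $\Mcg(\Sigma_g)$ permutes the $2^{g-1}(2^g-1)$ odd spin structures, so it acts on a graph with two vertices and that many edges. The group $\Mcg(\Sigma_{g,1})$ acts on the kernel of $\pi_1(\Sigma_{g,1})\to H_1(\Sigma_{g,1};\Z/2)$, and this action is not diagonal. We do not determine the optimal bound, and we do not decide whether $\Mcg(\Sigma_g)$ embeds in $\Out(F_n)$ for some very large $n$.

As in \cite{I} and \cite{AtSz}, we first show that Dehn twists go to Dehn twists, and then recover the surface from a tree of curves. A Dehn twist of $F_n$ is given by a cyclic splitting rather than by a multicurve, and the main work is to find surfaces inside these splittings. The edges of a splitting define cohomology classes. The mapping class group dictates the linear relations among these classes, and by a theorem of Whitney the relations dictate the underlying graph. We then show that the vertex groups are fundamental groups of pairs of pants (Lemmas \ref{L:span}--\ref{L:pants}). The space $X$ is built in Proposition \ref{P:core}, and closed surfaces are treated in Section \ref{S:closed}. Theorem \ref{Main} follows from Theorem \ref{Main2} and the next lemma, which is part of \cite[Lemma 2.2]{KW}.

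\begin{Lemma}[Kim--Wan]\label{L:KW}
For $g\ge 3$, in every complex representation of $\Mcg(\Sigma_{g,b})$ of dimension less than $2^g-1$, Dehn twists about nonseparating curves act unipotently.
\end{Lemma}

\section{Preliminaries}

In this section and the next, $S=\Sigma_{g,1}$ with $g\ge 5$, and $M=\Mcg(S)$. We put $F=F_n$, $V=H_1(F;\Q)$ and $V^*=H^1(F;\Q)$.

\subsection{Curves and pants.}\label{ss:curves}
Curves are simple and closed, $t_a$ is the Dehn twist about $a$, and $i(a,b)$ is the geometric intersection number. If $a$ is oriented, then $-a$ has the opposite orientation. The sign of the algebraic intersection number is chosen so that $t_b(x)=x+\langle x,b\rangle b$ in homology. The mapping class group of a compact orientable surface of genus at least $3$ is perfect, and is generated by twists about nonseparating curves. For these facts and the change of coordinates principle, see \cite{FM}.

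The group $M$ is generated by the twists about the \emph{Humphries curves} $c_0,\dots,c_{2g}$. Here $(c_1,\dots,c_{2g})$ is a chain, and $c_0$ meets $c_4$ once and misses the others.

For an oriented nonseparating curve $a$, let $M_a$ be its stabilizer. It is the image of the mapping class group of $S$ cut along $a$. Hence it is perfect, and $t_a$ is central in it. Two disjoint curves form a \emph{generic pair} if their union has connected complement. Any two disjoint Humphries curves form a generic pair. If $(a,b)$ is a generic pair, or if $i(a,b)=1$, then
\begin{equation}\label{e:gen}
M=\langle M_a,M_b\rangle,
\end{equation}
as one sees by taking $(a,b)=(c_{2g},c_1)$ or $(c_{2g},c_{2g-1})$.

A pair of pants $P$ in the interior of $S$ is \emph{standard} if its complement is connected. We always orient its boundary curves $a_1,a_2,a_3$ as $\partial P$. The group $M$ is transitive on standard pants with ordered boundary curves. The curves $c_0,c_1,c_3$ bound a standard pair of pants. We denote by $M_P$ the subgroup of $M$ supported in the complement of $P$.

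The \emph{$m$-prism} is the graph with vertices $(j,\varepsilon)\in\Z/m\times\{0,1\}$, in which $(j,\varepsilon)$ is joined to $(j\pm1,\varepsilon)$ and to $(j,1-\varepsilon)$. It is $3$-connected for $m\ge 3$. A \emph{prism system} is a multicurve $\sigma$ on $S$ whose dual graph is the $(g-1)$-prism. It cuts $S$ into $2g-3$ standard pants, called the pants of $\sigma$, and one piece $P_0$ containing $\partial S$. Any two curves of $\sigma$ form a generic pair. Every standard pair of pants belongs to some prism system.

\subsection{Splittings.}\label{ss:split}
A \emph{splitting} of $F$ is a minimal action without inversions on a simplicial tree, whose edge stabilizers are maximal cyclic subgroups. We also view it as a finite graph of groups, and the words edge and vertex refer to this graph unless we mention the tree. The vertex groups are finitely generated, and $\chi(F)$ is the sum of their Euler characteristics.

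We identify an edge with the splitting obtained by collapsing all other edges. Two splittings are \emph{compatible} if they have a common refinement. Finitely many pairwise compatible edges are the edges of a unique splitting \cite[Appendix A]{GL}. Let $e$ be compatible with $\Lambda$ but not an edge of $\Lambda$. In the common refinement, $e$ is collapsed to a vertex of $\Lambda$, and we say that $e$ \emph{lies in} this vertex.

A \emph{surface vertex} is a vertex with group $\pi_1(R)$, for a compact surface $R$, such that the incident ends of edges correspond bijectively to the boundary components of $R$. A splitting of $\pi_1(R)$ in which the boundary subgroups are elliptic is dual to a multicurve \cite[Section 5]{GL}. In particular a pair of pants has no such splitting with an edge.

An oriented edge $e$ defines a class $e^*\in V^*$, which counts the passages through $e$ with signs. The linear relations among these classes are exactly the coboundaries of the underlying graph, which we call \emph{cuts}. In a cut of minimal support, all nonzero coefficients have the same absolute value. We use three further results.

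\smallskip
\noindent(W) \cite{Wh}. Suppose that a bijection of edges identifies the cuts of a connected graph $G$ with those of a $3$-connected simple graph $G'$. Then it is induced by an isomorphism. If instead $G$ has the cuts of a subdivision of $G'$, then $G$ is this subdivision, up to reordering the edges within each subdivided edge.

\smallskip
\noindent(J) \cite{RS}, \cite[Sections 5 and 6]{GL}. Let $A$ be a finitely generated free group, freely indecomposable relative to a finite set $\mathcal H\subset A$. Consider two one-edge splittings of $A$ in which the elements of $\mathcal H$ are elliptic, and suppose that the edge group of each is hyperbolic in the other. Then $A$ is the fundamental group of a graph of groups with infinite cyclic edge groups, in which the elements of $\mathcal H$ are elliptic, and which has a vertex group $\pi_1(R)$ with the following properties. The incident edge groups, and the intersections of $\pi_1(R)$ with conjugates of $\langle w\rangle$ for $w\in\mathcal H$, are peripheral in the compact surface $R$. Both splittings are dual to essential nonperipheral curves on $R$.

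\smallskip
\noindent(C) \cite{Gu}. Let $T_1,T_2$ be the trees of two splittings with no common edge. Their \emph{core} is a simply connected $F$-invariant subcomplex of $T_1\times T_2$ with finite quotient, whose fibres over points of $T_1$ and $T_2$ are subtrees. The number of orbits of squares over a pair of edges $e_1,e_2$ depends only on these two one-edge splittings. It is $0$ if they are compatible. If they are dual to curves in a surface vertex, it is the geometric intersection number of the curves.

\subsection{Dehn twists of free groups.}
Given a splitting, choose for each oriented edge $e$ an element $z_e$ of the edge group, so that reversing $e$ inverts $z_e$. Inserting $z_e$ at every passage through $e$ defines an element $\tau\in\Out(F)$, called a \emph{Dehn twist}. It is the product of commuting twists about the single edges, and
\begin{equation}\label{e:hom}
\tau(x)=x+\sum_e e^*(x)[z_e]\qquad(x\in V),
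\end{equation}
where the sum is over unoriented edges.

If $z_e\ne1$, let $w_e$ be the generator of the edge group of which $z_e$ is a positive power. We call $w_e$, and its conjugacy class, the \emph{axis} of $e$. The twist is \emph{efficient} if all $z_e$ are nontrivial, all vertex groups are noncyclic, and the subtree fixed by each axis $w$ is a finite segment whose edges, coherently oriented, all have axis $w$. The following facts are due to Cohen and Lustig \cite{CL1,CL2}.

\smallskip
\noindent(E1) Every nontrivial Dehn twist $\tau$ has a unique efficient representative. Its splitting $T(\tau)$ is also that of the nontrivial powers of $\tau$. An element $\theta\in\Out(F)$ takes $T(\tau)$, with its axes, to $T(\theta\tau\theta^{-1})$.

\smallskip
\noindent(E2) A conjugacy class is periodic under $\tau$ if and only if it is elliptic in $T(\tau)$, and then it is fixed. The automorphisms representing $\tau$ which have noncyclic fixed subgroup correspond bijectively to the vertices of the tree, the fixed subgroup being the vertex stabilizer. Thus a generator of a maximal cyclic subgroup is an axis if and only if it is fixed by two such automorphisms.

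\smallskip
An element of $\Out(F)$ of at most linear growth has a power which is a Dehn twist \cite{KLV}. If it acts unipotently on $V$, then it is itself a Dehn twist (see \cite{BFH2} and \cite[Section 2]{AM}).

\begin{Lemma}\label{L:commute}
Let $\tau$ be a nontrivial Dehn twist, $e$ an oriented edge of $T(\tau)$, and let $\theta\in\Out(F)$ commute with $\tau$.
\begin{itemize}
\item[(a)] If $\theta$ fixes the conjugacy class of $w_e$, then it fixes $e$. This is always the case when $\theta$ is a Dehn twist.
\item[(b)] If $\theta$ is a nontrivial Dehn twist and $w_e$ is not an axis of $\theta$, then $e$ is compatible with $T(\theta)$.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) A representative of $\theta$ fixing $w_e$ acts on the tree and preserves the oriented finite segment fixed by $w_e$. So it fixes this segment pointwise. If $\theta$ is a Dehn twist, then it permutes the finitely many axes of $\tau$, and so fixes them by (E2).

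(b) By (a), $\theta$ induces outer automorphisms of the vertex groups of the one-edge splitting $e$. They grow at most linearly, and fix the conjugacy classes of the incident edge groups. After replacing $\theta$ by a power, they are Dehn twists, possibly trivial. The incident edge groups are elliptic in their efficient splittings, so we may insert these splittings at the vertices. We obtain a refinement $\Lambda$ of $e$ with noncyclic vertex groups, each fixed by a representative of $\theta$. Hence $\theta$ is a Dehn twist on $\Lambda$.

By (E2), at most one representative of $\theta$ with noncyclic fixed subgroup fixes $w_e$. Therefore $\theta$ does not twist about $e$, and $w_e$ is not the axis of a new edge. The subtree fixed by the axis of a new edge thus contains no lift of $e$, and lies in one of the inserted trees. Collapsing $e$ now gives an efficient representative of $\theta$, whose splitting is $T(\theta)$ by (E1).
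\end{proof}

\subsection{An algebraic criterion for a Dehn twist.}
The idea of exploiting the abelianization of the centralizer of a twist comes from Bridson \cite{Bri}.

\begin{Proposition}\label{P:twist}
If $\tau$ is a central element of a perfect subgroup $C$ of $\Out(F)$, then $\tau$ grows at most linearly. If in addition $\tau$ is unipotent on $V$, then it is a Dehn twist.
\end{Proposition}

\begin{proof}
Let $C_0<C$ have finite index and let $\lambda\colon C_0\to\Z$ be a homomorphism. Its transfer $C\to\Z$ is zero, and takes the value $[C:C_0]\lambda(x)$ on every $x\in C_0$ central in $C$. Hence $\lambda$ vanishes on the powers of $\tau$ in $C_0$. We show that faster than linear growth contradicts this.

If $\tau$ grows exponentially, then $C$ permutes its finitely many attracting laminations. The expansion factor homomorphism on the stabilizer of one of them is nonzero on a power of $\tau$ \cite[Section 3.3]{BFH1}.

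Suppose that $\tau$ grows polynomially, and faster than linearly. After passing to a power, represent it by a completely split train track map $f\colon G\to G$ \cite{FH1}. Every nonfixed edge $E$ satisfies $f(E)=Eu$ for a loop $u$ in lower edges, and $E$ is called linear if $u$ is a Nielsen path. Let $E$ be the lowest edge which is neither fixed nor linear. The paths $f^j_\#(u)$ have lengths tending to infinity, and there is no cancellation in the ray $E\,u\,f_\#(u)\,f_\#^2(u)\cdots$. A lift of this ray ends at a point $p\in\partial F$. By \cite[Section 3]{FH2}, the points obtained in this way from all nonfixed nonlinear edges have trivial stabilizers in $F$, and form a finite set of $F$-orbits depending only on $\tau$.

Consequently a finite index subgroup $C_0<C$ lifts uniquely to a group of automorphisms fixing $p$. The lift $\Phi$ of $\tau$ is central in it, and corresponds to the lift $\tilde f$ fixing the initial point of the ray. These automorphisms preserve the smallest free factor $A$ with $p\in\partial A$. This factor is noncyclic, and is carried by the edges below $E$. So, after taking a further power, $\Phi|_A$ represents a Dehn twist of $A$. By (E1), the lift of $C_0$ acts on the tree of its efficient splitting (a point, if the twist is trivial).

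We claim that $\Phi$ is hyperbolic on this tree. Otherwise $\Phi|_A$ is the representative which fixes some vertex group, composed with conjugation by an element of that group. Then $\Phi^j(y)$ has length $O(j)$ for every $y\in A$. Let $x$ be the terminal point of the first edge of the ray, and let $y,y'\in A$ not commute. The elements $\Phi^j(y)$ and $\Phi^j(y')$ move $x$ by $O(j)$. They also move $\tilde f^j(x)$ by $O(j)$, because the edges below $E$ grow at most linearly. The distance from $x$ to $\tilde f^j(x)$ grows faster than linearly. For large $j$ the translation axes of $\Phi^j(y)$ and $\Phi^j(y')$ therefore overlap in more than the sum of their translation lengths, and so these elements commute. This contradiction proves the claim.

Translation along the invariant line of $\Phi$ is now a homomorphism $C_0\to\Z$ which is nonzero on a power of $\tau$.
\end{proof}

\subsection{Equivariant families.}
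Let $W$ be a rational representation of $M$, and put $D_a=t_a-1$. Assume that
\begin{equation}\label{e:local}
M_a\ \text{acts trivially on}\ D_aW\ \text{for every nonseparating curve}\ a.
\end{equation}
In particular $D_a^2=0$. A \emph{family} is an $M$-equivariant map $v$ from the set of oriented nonseparating curves to $W$. Every vector fixed by $M_a$ is the value at $a$ of a unique family. A family is \emph{odd} if $v(-a)=-v(a)$. The next lemma is a variant of \cite[Lemma 2.6]{KW}.

\begin{Lemma}\label{L:family}
Every family is the sum of a constant $v_0\in W^M$ and an odd family $u$, and
\begin{equation}\label{e:transv}
D_bu(a)=\langle a,b\rangle u(b)\quad\text{whenever}\ i(a,b)\le 1.
\end{equation}
For a standard pair of pants, the vector $z(u)=u(a_1)+u(a_2)+u(a_3)$ is fixed by $M$, and hence does not depend on the pants.
\end{Lemma}

\begin{proof}
Let $i(a,b)=\langle a,b\rangle=1$, and put $u(b)=D_bv(a)$. This does not depend on $a$, by \eqref{e:local} and because $M_b$ is transitive on such curves $a$. The oriented curves $t_b(a)$ and $t_a^{-1}(b)$ are isotopic, so $v(a)+u(b)=v(b)-u(-a)$. Thus
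\[v_0=v(a)+u(-a)=v(b)-u(b)\]
is fixed by $M_a$ and by $M_b$, and so by $M$. By equivariance $v(c)+u(-c)=v_0=v(c)-u(c)$ for every $c$. Hence $u$ is odd, $v=v_0+u$, and \eqref{e:transv} holds.

Let $P$ be bounded by $c_0,c_1,c_3$. For every Humphries curve $b$, \eqref{e:transv} gives $D_bz(u)=\langle\partial P,b\rangle u(b)=0$.
\end{proof}

\begin{Lemma}\label{L:fixed}
Let $P$ be a standard pair of pants. Every $\xi\in W$ fixed by $M_P$ has the form $\xi_0+u_1(a_1)+u_2(a_2)$, where $\xi_0\in W^M$ and $u_1,u_2$ are odd families.
\end{Lemma}

\begin{proof}
We may assume that $a_1=c_1$, $a_2=c_0$ and $a_3=c_3$. Orient $d_1=c_2$ and $d_2=c_4$ so that $\langle a_j,d_j\rangle=1$. By \eqref{e:local} and Lemma \ref{L:family}, there are odd families $u_j$ with $D_{d_j}\xi-u_j(d_j)\in W^M$. Put $\xi_0=\xi-u_1(a_1)-u_2(a_2)$. Then $D_{d_j}\xi_0\in W^M$ by \eqref{e:transv}, and the other Humphries twists fix $\xi_0$. So $f\mapsto f\xi_0-\xi_0$ is a homomorphism $M\to W^M$. It vanishes because $M$ is perfect.
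\end{proof}

\section{Homomorphisms from $\Mcg(\Sigma_{g,1})$}

In this section we prove part (a) of Theorem \ref{Main2}. Let $\varphi\colon M\to\Out(F)$ be nontrivial, and suppose that $\tau_a=\varphi(t_a)$ is unipotent on $V$ for nonseparating $a$. By Proposition \ref{P:twist}, applied to $\varphi(M_a)$, the element $\tau_a$ is a nontrivial Dehn twist. We call the edges of $T(\tau_a)$ the \emph{edges over $a$}.

The group $M_a$ is generated by twists about nonseparating curves disjoint from $a$. By Lemma \ref{L:commute}(a), it fixes every oriented edge over $a$, and its axis. By \eqref{e:hom}, both $V$ and $V^*$ therefore satisfy \eqref{e:local}. An oriented edge $e$ over an oriented curve $a$ can be transported by $M$ to a well defined oriented edge $e(c)$ over every oriented nonseparating curve $c$. The classes $e^*(c)$ form a family in $V^*$.

We call $e$ \emph{visible} if $e^*$ is not fixed by $M$. We first study the visible edges. At the end it will turn out that there are no others.

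\begin{Lemma}\label{L:compat}
Let $e$ be a visible edge over $a$, and let $(a,b)$ be a generic pair. Then $w_e$ is not an axis of $\tau_b$, and $e$ is compatible with every edge over $b$.
\end{Lemma}

\begin{proof}
Suppose that $w_e$ is an axis of $\tau_b$. Its conjugacy class is then fixed by $M$, by \eqref{e:gen}. An element of $M$ reversing $a$ commutes with $t_a$, so it fixes $e$ by Lemma \ref{L:commute}(a). Thus $e^*(-a)=e^*(a)$, and $e^*$ is fixed by $M$ by Lemma \ref{L:family}. This is a contradiction. The second assertion follows from Lemma \ref{L:commute}(b).
\end{proof}

\begin{Lemma}\label{L:cuts}
Let $e$ be visible. Then the family $u(c)=e^*(c)$ is odd. For a prism system $\sigma$, the linear relations among the classes $u(c)$, $c\in\sigma$, are exactly the cuts of the prism.
\end{Lemma}

\begin{proof}
For the moment write $e^*(c)=v_0+u(c)$ as in Lemma \ref{L:family}, where $u\ne0$. By Lemma \ref{L:compat}, the edges $e(c)$ and $e(-c)$, for $c\in\sigma$, form a splitting. The class $u(c)=\frac12(e^*(c)-e^*(-c))$ is pulled back from its underlying graph. On an embedded cycle $\gamma$ of this graph, it takes a value in $\frac12\Z\cap[-1,1]$. Summing over the pants of $\sigma$, we see that $(2g-3)z(u)$ is the sum of three classes $u(c)$. Since $z(u)(\gamma)\in\frac12\Z$ and $2g-3\ge7$, we get $z(u)(\gamma)=0$. Embedded cycles span the homology of the graph, so $z(u)=0$.

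Hence every cut of the prism is a relation among the $u(c)$. Conversely, suppose only that $\sum x_cu(c)$ is fixed by $M$. An embedded cycle of the prism is realized by a curve $b$ meeting each curve of $\sigma$ at most once. Applying $D_b$ gives $\sum x_c\langle c,b\rangle=0$. So $(x_c)$ is a cut.

It remains to show that $v_0=0$. Take a pair of pants $P$ of $\sigma$, and $d\in\sigma$ not in $\partial P$. If $v_0\neq0$, then by the previous paragraph the five edges $e(a_1),e(a_2),e(a_3),e(d),e(-d)$ are distinct, and up to scaling their classes satisfy only the relation
\[2\big(e^*(a_1)+e^*(a_2)+e^*(a_3)\big)=3\big(e^*(d)+e^*(-d)\big).\]
This would be a cut of minimal support whose coefficients have different absolute values, which is impossible.
\end{proof}

Fix a visible edge $e$ and its family $u$. Over each curve $c$ of a prism system, choose any edge whose class is $\pm u(c)$. By Lemmas \ref{L:compat} and \ref{L:cuts} and (W), \emph{these edges form a splitting whose underlying graph is the prism}.

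In particular, for a standard pair of pants $P$, the edges $e(a_1),e(a_2),e(a_3)$ form a splitting with two vertices. We call the vertex corresponding to $P$ \emph{inner} and the other one \emph{outer}, and denote their groups by $A_P$ and $B_P$. The group $M_P$ fixes both vertices, and is transitive on the nonseparating curves $c$ of $S\setminus P$. For such $c$, the class $u(c)$ therefore vanishes on $A_P$ and does not vanish on $B_P$. So the definition does not depend on the prism system, and is $M$-equivariant.

\begin{Lemma}\label{L:span}
The space $H_1(A_P;\Q)$ is spanned by the three edge groups.
\end{Lemma}

\begin{proof}
Let $\Xi_P\subset V^*$ consist of the classes vanishing on $B_P$. Then $f\Xi_P=\Xi_{f(P)}$ for $f\in M$. A homomorphism $A_P\to\Q$ killing the edge groups extends to an element of $\Xi_P$. So we have to prove that $\Xi_P$ vanishes on $A_P$.

Let $P_1,\dots,P_r$ be pairwise nonadjacent pants of a prism system $\sigma$. We can choose the edges over $\sigma$ so that all the groups $A_{P_l}$ are vertex groups of one prism splitting. Then $A_{P_l}$ is conjugate into $B_{P_m}$ for $l\ne m$. Hence:
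\begin{equation}\label{e:indep}
\text{if}\ \xi_l\in\Xi_{P_l}\ \text{and}\ \textstyle\sum_l\xi_l=0,\ \text{then each}\ \xi_l\ \text{vanishes on}\ A_{P_l}.
\end{equation}
The prism stays connected when $P_1$ and $P_2$ are removed, so the images of $B_{P_1}$ and $B_{P_2}$ span $V$. Thus
\begin{equation}\label{e:zero}
\Xi_{P_1}\cap\Xi_{P_2}=0.
\end{equation}

We first show that $M_P$ acts trivially on $\Xi_P$. Take $P=P_1$, and a curve $d\in\sigma$ not in $\partial P_1\cup\partial P_2$. It is nonseparating in $S\setminus P_1$ and in $S\setminus P_2$, so some $f\in M_d$ takes $P_1$ to $P_2$. For $\xi\in\Xi_P$, the vector $D_d\xi$ lies in $\Xi_{P_1}$ and is fixed by $f$. It is zero by \eqref{e:zero}. The conjugates of $t_d$ in $M_P$ generate $M_P$, which proves the assertion.

The stabilizer of $P$ therefore acts on $\Xi_P$ through the symmetric group on $\{a_1,a_2,a_3\}$. Every representation of this group is spanned by vectors fixed by a $3$-cycle or by a transposition. Let $\xi\in\Xi_P$ be such a vector, and write $\xi=\xi_0+u_1(a_1)+u_2(a_2)$ by Lemma \ref{L:fixed}.

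If a $3$-cycle fixes $\xi$, then averaging gives $\xi=\xi_0+\frac13(z(u_1)+z(u_2))$. So $\xi$ is fixed by $M$, and $\xi=0$ by \eqref{e:zero}.

If the transposition of $a_2$ and $a_3$ fixes $\xi$, then averaging gives
\[\xi=\xi_0+\tfrac12z(u_2)+u_1(a_1)-\tfrac12u_2(a_1).\]
So $\xi=v(a_1)$ for a family $v$. By equivariance, $v(c)\in\Xi_{P'}$ whenever $c$ is an oriented boundary curve of a standard pair of pants $P'$. By Lemma \ref{L:family}, the sum $\sum_{c\subset\partial Q}v(-c)$ is the same for all standard pants $Q$. Label the prism so that $P_0=(2,0)$, and equate these sums for $Q=(0,0)$ and $Q=(1,1)$. We get a relation as in \eqref{e:indep}, involving the pairwise nonadjacent pants $(-1,0)$, $(1,0)$, $(0,1)$ and $(2,1)$. The pants $(-1,0)$ contribute a single term $v(c)$, which therefore vanishes on their inner group. By equivariance $\xi$ vanishes on $A_P$. The other transpositions are treated by relabelling.
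\end{proof}

\begin{Lemma}\label{L:rank}
The edge $e(a)$ is the only edge over $a$ with class $\pm u(a)$. In particular $e(-a)$ is $e(a)$ reversed. The group $A_P$ has rank $2$, and the axes $w_j$ of the edges $e(a_j)$ satisfy $[w_1]+[w_2]+[w_3]=0$ in $H_1(A_P;\Q)$.
\end{Lemma}

\begin{proof}
Suppose that there are $r\ge2$ such edges. By (W), all of them over a prism system form the prism with each edge subdivided into $r$ edges. Those over $\partial P$ form three paths of length $r$ from an inner to an outer vertex, and the stabilizer of $P$ permutes these paths. All vertex groups are noncyclic: the group of a vertex inside a path contains a vertex group of some $T(\tau_{a_j})$, and the inner group contains axes over different curves. Apply Lemma \ref{L:span} with $e$ replaced by the edge over $a_1$ next to the outer vertex. The corresponding group $A_P$ splits with at least four noncyclic vertex groups, so it has rank at least $5$. This contradicts Lemma \ref{L:span}.

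Let $w(c)$ be the axis of $e(c)$. The classes $[w(c)]\in V$ now form an odd family. For adjacent pants $P,P'$ of a prism system $\sigma$, Lemma \ref{L:family} gives
\[\sum_{c\subset\partial P}[w(c)]-\sum_{c\subset\partial P'}[w(c)]=0.\]
In this relation the common curve has coefficient $2$. By the Mayer--Vietoris sequence of a graph of groups, a relation in $V$ among the edge groups is a sum of relations which hold in the homology of single vertex groups. So the three axes satisfy a nontrivial relation in $H_1(A_P;\Q)$ or in $H_1(A_{P'};\Q)$, and by equivariance in both.

The group $A_P$ is noncyclic by Lemma \ref{L:compat}. By Lemma \ref{L:span} it has rank $2$, and the relation is unique up to scaling. The relation is then invariant under a $3$-cycle, so its coefficients are equal.
\end{proof}

\begin{Lemma}\label{L:pants}
The inner vertex is a surface vertex, and its surface is a pair of pants.
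\end{Lemma}

\begin{proof}
Let $P,P'$ be adjacent pants of a prism system, with common curve $x$. Their union $Y$ is a four-holed sphere with connected complement. Let $a_1,a_2\subset P$ and $a_3,a_4\subset P'$ be its boundary curves, and let $w_j=w(a_j)$. The splitting formed by the four edges $e(a_j)$ has a vertex group
\[A=A_P*_{\langle w(x)\rangle}A_{P'}\]
of rank $3$. The classes $[w_j]$ span $H_1(A;\Q)$, and their only relation is that their sum is zero. In a free splitting of $A$ relative to the $w_j$, this relation forces all four into one factor, which then has rank $3$. So $A$ is freely indecomposable relative to the $w_j$.

Take $f\in M$ which preserves $Y$, interchanges $a_1$ and $a_3$, and fixes $a_2$ and $a_4$. It permutes the four oriented edges, which all point to the same vertex, so it preserves $A$. It takes the above splitting of $A$ to a second one. The two edge groups have classes $\pm([w_1]+[w_2])$ and $\pm([w_2]+[w_3])$. The second class is neither in the span of $[w_1],[w_2]$ nor in that of $[w_3],[w_4]$. Hence the second edge group is hyperbolic in the first splitting, and conversely by symmetry.

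By (J), the first splitting is dual to a curve on a surface $R$. It is an amalgam over a maximal cyclic subgroup, so the curve separates $R$ into two surfaces of negative Euler characteristic. As $\chi(A)=-2$, both have Euler characteristic $-1$, and all other vertex groups in (J) are cyclic.

Thus $A_P$ is a graph of groups with one vertex group $\pi_1(R_1)$, where $\chi(R_1)=-1$, and all other vertex groups cyclic. Each of $w_1,w_2,w(x)$ has a power conjugate into a boundary subgroup of $R_1$. Their homology classes are pairwise nonproportional, so $R_1$ has three boundary components and is a pair of pants. Its boundary curves are conjugate to $w_1^{k_1}$, $w_2^{k_2}$ and $w(x)^{\pm1}$, and Lemma \ref{L:rank} gives $|k_1|=|k_2|=1$. So the boundary subgroups are maximal cyclic. Finally, the underlying graph is a tree, because elliptic elements span $H_1(A_P;\Q)$. It follows that $A_P=\pi_1(R_1)$.
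\end{proof}

Let $e_1(a),\dots,e_k(a)$ be all the visible edges over $a$, numbered equivariantly. By Lemma \ref{L:rank}, the numbering does not depend on the orientation of $a$. Let $\tau_{a,i}$ be the factor of $\tau_a$ which twists about $e_i(a)$.

\begin{Lemma}\label{L:cross}
Let $i(a,b)=1$. Then $e_i(a)$ is compatible with every edge over $b$ except $e_i(b)$. The edges $e_i(a)$ and $e_i(b)$ are dual to curves meeting once in an orientable surface vertex of some splitting. The elements $\tau_{a,i}$ and $\tau_{b,i}$ are single Dehn twists about these curves, of the same handedness.
\end{Lemma}

\begin{proof}
Let $\sigma$ be a prism system and let $Y$ be the union of its pants. We may assume that $a,b\subset Y$ and $a\in\sigma$. Let $\Lambda$ be the splitting formed by the edges $e_i(c)$, $c\in\sigma$.

Any other edge $e'$ over $a$ is compatible with $\Lambda$. We claim that it lies in the vertex $P_0$. Suppose that it lies in a pants vertex. A pants group does not split relative to its boundary, so the common refinement has a vertex with cyclic group, incident to $e'$ and to an edge of $\Lambda$. All edges at this vertex have the same axis up to inversion. By Lemma \ref{L:compat} they are all over $a$. But then the group of this vertex contains a vertex group of $T(\tau_a)$, which is noncyclic. This proves the claim.

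Collapse the edges of $\Lambda$ which are not over $\partial Y$. By Lemma \ref{L:pants} we obtain a splitting with a surface vertex $R$ and one other vertex. The surface $R$ is orientable by Lemma \ref{L:rank}. The edge $e_i(a)$ is dual to a curve $\alpha\subset R$, and all other edges over $a$ lie in the other vertex. The element $t_at_b$ fixes the oriented edges of this splitting and takes $a$ to $b$. So $e_i(b)$ is dual to a curve $\beta\subset R$, and all other edges over $b$ lie in the other vertex. This gives the assertion on compatibility.

The curves $\alpha$ and $\beta$ are not isotopic, because $e_i^*(a)\ne\pm e_i^*(b)$ by \eqref{e:transv}. The elements $\tau_a$ and $\tau_b$ induce on $R$ nonzero powers of $t_\alpha$ and $t_\beta$ which satisfy the braid relation. By \cite[Section 3]{IM}, this happens only if $i(\alpha,\beta)=1$ and the exponents are both $1$ or both $-1$.
\end{proof}

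Write $\tau_a=\tau_a'\tau_a''$, where $\tau_a'=\tau_{a,1}\cdots\tau_{a,k}$ and $\tau_a''$ twists about the remaining edges. We now extract surfaces from a product of two trees, a method going back to Fujiwara and Papasoglu \cite{FP}.

\begin{Proposition}\label{P:core}
There is a diagonal homomorphism $\varphi'\colon M\to\Out(F)$ such that $\varphi'(t_c)=\tau_c'$ for every Humphries curve $c$.
\end{Proposition}

\begin{proof}
We may assume that $k\ge1$. The visible edges over $c_0,c_1,c_3,\dots,c_{2g-1}$ form a splitting with tree $T_1$, and those over $c_2,c_4,\dots,c_{2g}$ form one with tree $T_2$. By Lemmas \ref{L:compat} and \ref{L:cross}, the translation length of the axis of $e_i(c_j)$ in the opposite tree is the number $m_j\ge1$ of Humphries curves meeting $c_j$. In particular the splittings have no common edge. Let $C$ be their core.

By (C), there is one orbit of squares for each pair $e_i(c_j),e_i(c_l)$ with $i(c_j,c_l)=1$, and there are no other squares. The fibre of $C$ over the midpoint of a lift of $e_i(c_j)$ is a subtree invariant under the edge group, with $m_j$ orbits of edges. It contains the invariant line of that group, which already has $m_j$ orbits of edges. So the fibre is this line. Consequently every edge of $C$ lies in exactly two squares and has trivial stabilizer.

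Remove small open cones about the vertices of $C$ and divide by $F$. We obtain a compact surface $R$. The lines just described project to two-sided curves $\gamma_{i,j}$, and $R$ is a regular neighbourhood of their union. Two of them, $\gamma_{i,j}$ and $\gamma_{i,l}$, meet once when $i(c_j,c_l)=1$, and there are no other intersections. Thus $R$ has components $R_1,\dots,R_k$.

The stabilizer of a vertex of $C$ is an intersection of two finitely generated subgroups, so it is finitely generated. Replace the cone at each vertex, equivariantly, by a Cayley tree of its stabilizer. This gives a simply connected space with a free action of $F$. Its quotient $X$ is obtained by attaching $R$ along its boundary to a disjoint union of roses, and $\pi_1(X)=F$. The edge $e_i(c_j)$ is dual to $\gamma_{i,j}$. By Lemma \ref{L:cross}, $\tau_{c_j,i}$ is induced by a single Dehn twist about $\gamma_{i,j}$.

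The Humphries curves intersect in the pattern of a tree, and only $c_4$ carries three intersection points. Hence $R_i$ is homeomorphic to a regular neighbourhood of the Humphries curves in $S$, by a map taking $\gamma_{i,j}$ to $c_j$. The braid relations show that the twists $\tau_{c_j,i}$ are all right-handed for one orientation of $R_i$. We can make the homeomorphism respect this orientation, because a reflection of $S$ preserves every Humphries curve.

This neighbourhood has two boundary curves. One is parallel to $\partial S$. The other bounds a disc in the pants $P$ with boundary $c_0,c_1,c_3$; let $\delta\subset\partial R_i$ correspond to it. The curves $\gamma_{i,0},\gamma_{i,1},\gamma_{i,3}$ and $\delta$ bound a four-holed sphere $B\subset R_i$. The first three of them cut $X$ into two parts, which correspond to the inner and the outer vertex. The class $e_i^*(c_5)$ does not vanish on $R_i\setminus B$, so $B$ is in the inner part.

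The inner part is therefore $B\cup Z$, where $Z$ is connected and $B$ is attached to it along $\delta$. Its fundamental group has rank $2$. If $\delta$ were nontrivial in $F$, this group would be an amalgam of Euler characteristic at most $-2$. So $\delta$ is attached by a null-homotopic map, the group is $F_2*\pi_1(Z)$, and $\pi_1(Z)=1$. It follows that $Z$ contains no component of $R$, and is a single point. Thus $R_i\cup Z$ is a copy of $S$.

We have presented $X$ as $k$ copies of $S$ attached to a graph. The corresponding diagonal homomorphism sends $t_{c_j}$ to $\tau'_{c_j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}(a)]
Twists about compatible edges commute. By Lemmas \ref{L:compat} and \ref{L:cross}, $\tau_c'$ commutes with $\tau_d''$ for all Humphries curves $c$ and $d$. Hence $\varphi''(f)=\varphi'(f)^{-1}\varphi(f)$ defines a homomorphism, with $\varphi''(t_c)=\tau_c''$ for Humphries curves $c$.

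Let $V_0\subset V$ be the common kernel of the classes in $V^*$ fixed by $\varphi(M)$. Then $\varphi(M)$ acts trivially on $V/V_0$. By \eqref{e:hom} and the definition of visibility, $\varphi''(M)$ acts trivially on $V_0$. If $c_j$ meets $c_l$, then \eqref{e:hom} and Lemma \ref{L:cross} give $(\tau_{c_j}-1)[\gamma_{i,l}]=\pm[\gamma_{i,j}]$, so $[\gamma_{i,j}]\in V_0$. Therefore $\varphi'(M)$ acts trivially on $V/V_0$, and so does $\varphi''(M)$.

The image of $\varphi''(M)$ in $\mathrm{GL}(V)$ is thus abelian, and hence trivial. The kernel of $\Out(F)\to\mathrm{GL}(V)$ is residually nilpotent \cite{BL}, so it has no nontrivial perfect subgroup. Hence $\varphi''$ is trivial and $\varphi=\varphi'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By Lemma \ref{L:KW} the homomorphism is diagonal, with $k\ge1$. Each attaching loop is essential in $X_0$, since otherwise $\pi_1(\Sigma_g)$ would be a free factor of $F$. So $X$ is aspherical, $\chi(X_0)\le0$, and $1-2g=k(1-2g)+\chi(X_0)$. Hence $k=1$ and $X_0$ is homotopy equivalent to a circle. The attaching map has degree $\pm1$, because $H_1(X;\Z)$ is torsion free. Thus $S\to X$ is a homotopy equivalence.
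\end{proof}

\section{Closed surfaces}\label{S:closed}

\begin{proof}[Proof of Theorem \ref{Main2}(b)]
Compose the homomorphism with the surjection $\Mcg(\Sigma_{g,1})\to\Mcg(\Sigma_g)$. The result is diagonal. Suppose that $k\ge1$. As the attaching loops are essential, the fundamental group of a copy of $\Sigma_{g,1}$ is a noncyclic vertex group of a graph of groups with cyclic edge groups. So it is its own normalizer in $F$. A mapping class in the kernel therefore acts on $\pi_1(\Sigma_{g,1})$ by an inner automorphism, and is a power of the boundary twist. But the kernel contains the whole disc pushing subgroup. Hence $k=0$.
\end{proof}

Now let $N=N_h$, where $h\in\{2g+1,2g+2\}$. Suppose that $\varphi\colon\mathcal T(N)\to\Out(F)$ is nontrivial and satisfies the hypothesis of Theorem \ref{Main2}. We will show that $F$ is the fundamental group of a closed surface, which is absurd.

Call a union of disjoint two-sided curves and subsurfaces \emph{good} if its complement is connected and nonorientable. Twists about good curves generate $\mathcal T(N)$ \cite[Lemma 2.11]{AtSz}. Up to inversion they are conjugate in $\mathcal T(N)$, because the complement of a good curve supports a crosscap slide. So their images $\tau_a$ are all nontrivial and unipotent on $V$.

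\begin{Lemma}\label{L:good}
For a good curve $a$, the element $\tau_a$ is a Dehn twist. Let $\sigma$ be a multicurve in which every pair of curves is good. Then the edges over $\sigma$ form a splitting with noncyclic vertex groups. If three curves of $\sigma$ bound a good pair of pants $P$, then each edge over $\partial P$ has exactly one end at a pants vertex belonging to $P$. Each such vertex is incident to one edge over each curve of $\partial P$.
\end{Lemma}

\begin{proof}
By the classification of surfaces, a good pair of curves is a generic pair in some subsurface $\Sigma_{g,1}\subset N$. Likewise, a good pair of pants is standard in such a subsurface. The restriction of $\varphi$ to this subsurface is diagonal, and the edges over a curve are dual to its copies in $X$. So the edges over $\sigma$ are pairwise compatible, and their edge groups are pairwise nonconjugate. The latter excludes cyclic vertex groups.

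The copies of $P$ in $X$ are pants vertices of the splitting formed by the edges over $\partial P$. These are the vertices belonging to $P$. No further edge over $\sigma$ lies in them, since that would create a cyclic vertex group.
\end{proof}

If two good pants of $\sigma$ share exactly one curve, then the vertices belonging to them are different. They therefore occupy the two ends of every edge over the common curve.

\begin{proof}[Proof of Theorem \ref{Main2}(c)]
We glue oriented pairs of pants in the pattern of the $m$-prism. Along the edges from $(j,0)$ to $(j+1,0)$ we make the orientations disagree, and along all other edges we make them agree. Each of the $m$ squares of the prism then carries an orientation reversing loop.

For $h=2g+2$, take $m=g$. This gives a pants decomposition $\sigma$ of $N$. Two edges lie in at most four squares, a vertex lies in two, and $m\ge5$. So all pairs of curves and all pants of $\sigma$ are good. By Lemma \ref{L:good}, every vertex of the splitting over $\sigma$ is a pants vertex. Hence $F$ is a closed surface group.

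For $h=2g+1$, take $m=g-1$ and add a crosscap to one pair of pants. Call the resulting piece $Q$, and the multicurve $\sigma$. All pairs of curves and all the remaining pants are good. We can choose $c\in\sigma$, disjoint from $Q$, so that $Q\cup c$ is good. Since $h\ge11$, the classification of surfaces gives a second three-holed projective plane $Q'$, disjoint from $Q$ and with $c\subset\partial Q'$, such that $Q\cup Q'$ is good.

Apply Lemma \ref{L:good} to $\sigma$ and collapse the edges which are not over $\partial Q$. The pants vertices merge into surface vertices of the splitting $\Lambda$ over $\partial Q$, and the edges over $c$ lie in these surface vertices.

The same is true for each other curve $c'$ of $\partial Q'$. Indeed, there is a two-sided curve $d$, disjoint from $Q$, which meets each of $c$ and $c'$ once. It is good, and a product of twists about $c$, $d$ and $c'$ takes $c$ to $c'$. By Lemma \ref{L:commute}(a), this product fixes every oriented edge of $\Lambda$, and so every vertex.

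Thus all edges over $\partial Q'$ lie in surface vertices of $\Lambda$. The roles of $Q$ and $Q'$ are symmetric, so all edges over $\partial Q$ lie in surface vertices of the splitting $\Lambda'$ over $\partial Q'$.

Consider a vertex $v$ of the common refinement of $\Lambda$ and $\Lambda'$. It is incident to an edge over $\partial Q$ or over $\partial Q'$. So it collapses into a surface vertex of $\Lambda'$ or of $\Lambda$. The refinement has no cyclic vertex groups, so $v$ is obtained by cutting that surface along a multicurve, and is itself a surface vertex. Hence $F$ is again a closed surface group.

In both cases we have a contradiction, and so $\varphi$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Each of the surfaces considered contains $\Sigma_{g,1}$. By Lemma \ref{L:KW}, the twist about a nonseparating curve of this subsurface acts unipotently on $V$. Now apply Theorem \ref{Main2}.
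\end{proof}

\end{document}
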